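# Smooth and Sobolev gauge groups are amenable exactly in dimension at most two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the gauge group of a principal bundle with compact connected non-abelian structure group over a compact manifold of dimension $d$. In each of the classes $C^\infty$, $C^k$ ($k\ge2$) and $H^s$ ($s>d/2$), we prove that this group is amenable if and only if it is skew-amenable, if and only if $d\le2$. This answers, for these classes, questions of Carey–Grundling and of Pestov.

## 1. Introduction

A bounded function $F$ on a topological group is *right uniformly continuous* if $\sup_u|F(vu)-F(u)|\to0$ as $v\to1$. It is *left uniformly continuous* if the same holds with $uv$ in place of $vu$. The group is *amenable* if there is a left-invariant mean on the first class of functions, and *skew-amenable* if there is one on the second.

Let $X$ be a compact connected smooth manifold of dimension $d\ge1$, possibly with boundary. Let $K$ be a compact connected Lie group and $P\to X$ a smooth principal $K$-bundle. The gauge group is the group of vertical automorphisms of $P$. For trivial $P$ it is the group of maps $X\to K$. Each regularity class carries its natural topology, and $\mathcal G^\infty$ denotes the smooth gauge group.

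### Previous results

Carey and Grundling [3] asked whether $C^\infty(X,SU(n))$, $C^k(X,SU(n))$ and $H^k(X,SU(n))$ are amenable. Pestov [7, Question 2] asked whether gauge groups are skew-amenable; see also [9]. The known results concern the interval and the circle.

* The groups of continuous paths and loops are amenable, by work of Malliavin and Malliavin [6].
* The groups of $H^1$ paths and loops, their based versions and their central extensions are skew-amenable (Pestov [7]).
* The $H^1$ path and loop groups are also amenable (Pestov [8]).

The paper [8] records the Carey–Grundling question as open in all other cases, including smooth loops.

### New results

**Theorem 1.** *Let $K$ be non-abelian. Let $G$ be the gauge group of class $C^\infty$, of class $C^k$ with $k\ge2$, or of class $H^s$ with real $s>d/2$. Then*
$$G\text{ is amenable}\iff G\text{ is skew-amenable}\iff d\le2 .$$
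*The same holds for the based subgroup of $G$, and for central extensions of either group.*

Both directions hold in stronger forms.

**Theorem 2.** *Let $d\le2$.*

(a) *For every finite $D\subset\mathcal G^\infty$ and $\varepsilon>0$, there is a Borel probability measure $\mu$ on $\mathcal G^\infty$ with $\|g\mu-\mu\|_{TV}\le\varepsilon$ for all $g\in D$. Hence $\mathcal G^\infty$ has a left-invariant mean on all bounded Borel functions.*

(b) *The gauge groups of classes $C^\infty$, $C^k$ $(k\ge0)$ and $H^s$ $(s>d/2)$ are amenable.*

(c) *Those of classes $C^\infty$, $C^k$ $(k\ge2)$ and $H^s$ $(s>d/2)$ are skew-amenable.*

Here $\|\cdot\|_{TV}$ is the supremum over Borel sets.

**Theorem 3.** *Let $d\ge3$, and let $K$ and $G$ be as in Theorem 1. There are $g_1,\dots,g_m\in\mathcal G^\infty$, supported in any prescribed ball, and bounded functions $F_1,\dots,F_m$ on $G$, both left and right uniformly continuous, such that*
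$$\sum_j\bigl(F_j(g_ju)-F_j(u)\bigr)\ge1\qquad\text{for all }u\in G.$$

*Deduction of Theorem 1.* For $d\ge3$, Theorem 3 excludes both kinds of invariant mean on $G$, on its based subgroup, and on any group mapping continuously onto one of them.

For $d\le2$, apply Theorem 2 and the following permanence results. Normal cocompact subgroups of Polish groups inherit amenability [8] and skew-amenability [7]. Central extensions preserve skew-amenability [7] and, classically, amenability. ∎

We do not decide the classes $C^0$ and $C^1$ when $d\ge3$, or skew-amenability in class $C^1$.

### Methods

For Theorem 2 we add noise of large variance to a connection, as in [6, 7]. We smooth the noise covariantly, a device used in stochastic quantisation (see [2]). We then remove the errors by an asymptotic coupling (compare [4]) with Nash–Moser scales.

For Theorem 3 we construct bounded vector fields of positive divergence on the group by induction on scales. This was suggested by group synchronization on grids [1].

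The threshold comes from frequency space: discs have zero capacity in $\mathbb R^2$, whereas Hardy's inequality holds in $\mathbb R^3$. We use the standard embedding, trace, multiplication, interpolation and Poincaré inequalities for Sobolev spaces freely.

## 2. Dimension at most two

### 2.1. Reductions and notation

The assertions of Theorem 2 pass to images under continuous surjective homomorphisms. If $X$ has boundary, we double it. If $X$ is a circle, we pull $P$ back to $X\times S^1$ and replace $H^s$ by $H^{s+1/2}$. The restriction homomorphisms are onto. Indeed, smooth gauge transformations extend and are dense, and elements near $1$ are exponentials of sections, which extend. So we assume that **$X$ is a closed surface**.

Realise $K$ by orthogonal matrices. Fix a Riemannian metric and a smooth reference connection, with covariant derivative $\nabla$. Identify the space $\mathcal A$ of smooth connections with the smooth sections of $E=T^*X\otimes\operatorname{ad}P$. Then
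$$\nabla_A=\nabla+\operatorname{ad}A,\qquad g\cdot A=gAg^{-1}-(\nabla g)g^{-1}.$$

### 2.2. Covariant smoothing

Let $\eta$ be a real radial Schwartz function on $\mathbb R^2$ with integral $1$ and all other moments zero. Put
$$\gamma^2=\int|v|^2\eta(v)^2\,dv .$$
*We can make $\gamma$ arbitrarily small.* To do so, take $\hat\eta(p)=\psi(M^{-1}\log|p|)$, where $\psi$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Then $\gamma^2$ is a constant times $\int|\nabla\hat\eta|^2=O(1/M)$.

Fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ near $0$ and supported within the injectivity radius. For $0<r\le1$ put $\eta_r(v)=r^{-2}\eta(v/r)\chi(v)$. Let $U_A(x,y):E_y\to E_x$ be $\nabla_A$-parallel transport along the short geodesic. Define
$$S_{A,r}f(x)=\int_{T_xX}\eta_r(v)\,U_A(x,\exp_xv)\,f(\exp_xv)\,dv .$$
This operator has a smooth kernel, and $S_{g\cdot A,r}=\operatorname{Ad}_gS_{A,r}\operatorname{Ad}_g^{-1}$.

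**Lemma 4.** *There are constants $C_*$, independent of $\eta$, and $C_m$, depending on $\eta$, such that for all $A,A',r,f$,*
$$\|S_{A,r}-S_{A',r}\|_{HS}\le C_*\gamma\|A-A'\|_{L^2},\tag{1}$$
$$\|f-S_{A,r}f\|_{L^2}\le C_mr^m\sum_{j\le m}\|\nabla_A^jf\|_{L^2}.\tag{2}$$

*Proof.* Parallel transports are isometries, so Duhamel's formula gives
$$|U_A-U_{A'}|(x,\exp_xv)\le C|v|\int_0^1|A-A'|(\exp_xtv)\,dt .$$
The geodesic flow preserves $dx\,dv$ and $|v|$. Thus the squared Hilbert–Schmidt norm in (1) is at most $C\|A-A'\|_{L^2}^2\int|v|^2\eta_r^2$. In dimension two the last integral is at most $\gamma^2$.

For (2), consider $t\mapsto U_A(x,\exp_xtv)f(\exp_xtv)$. Its $j$-th derivative at $0$ is $\nabla_A^jf(x)(v,\dots,v)$. Its $m$-th derivative is bounded by $|v|^m|\nabla_A^mf|(\exp_xtv)$. The moments of $\eta_r$ agree with those of the Dirac mass up to $O(r^m)$, and $\int|v|^m|\eta_r|\le C_mr^m$. Now apply Taylor's formula. The remainder is bounded by Cauchy–Schwarz and the same invariance of $dx\,dv$. ∎

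### 2.3. A random connection

Let $1<\alpha\le3/2$ and $0<r_0\le1/2$, and put $r_n=r_0^{\alpha^n}$ for $n\ge-1$. Let $0<R_n\le R_0$, and let $W_n$ be independent white noises on $L^2(X,E)$. Define
$$A_0=0,\qquad A_{n+1}=A_n+R_nS_{A_n,r_n}W_n.\tag{3}$$

**Lemma 5.** *For $j\ge0$, $2\le p<\infty$ and $x\in X$,*
$$\|\nabla^jA_n(x)\|_{L^p(\mathbb P)}\le Cr_{n-1}^{-j-1},\qquad
\|\nabla^j(A_{n+1}-A_n)(x)\|_{L^p(\mathbb P)}\le CR_nr_n^{-j-1}.$$
*The constant depends on $j,p,\eta,\alpha,R_0$, but not on $x,n,r_0$ or $R_1,R_2,\dots$*

*Proof.* We use induction on $j$, for all $p$ at once. Write $r=r_n$, $\ell=\operatorname{dist}(x,y)$ and $M_n=\sup_x\|\nabla^jA_n(x)\|_{L^p(\mathbb P)}$. The kernel of $S_{A_n,r}$ is $k_r(x,y)U_{A_n}(x,y)$, where
$$|\nabla_x^ik_r|\le C_{i,N}\,r^{-2-i}(1+\ell/r)^{-N}.$$
Let $(y_t)_{0\le t\le1}$ be the geodesic from $y$ to $x$. For $l\ge1$ put
$$b_l=\int_0^1\Bigl(\ell\,|\nabla^lA_n|+\sum_{i<l}|\nabla^iA_n|\Bigr)(y_t)\,dt.$$
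In a $\nabla$-parallel frame, the transport equation has the skew coefficient $-\operatorname{ad}A_n(\dot y_t)$. The $l$-th $x$-derivative of this coefficient has $L^1(dt)$ norm at most $Cb_l$. By repeated use of Duhamel's formula, $|\nabla_x^iU_{A_n}|$ is bounded by a constant times a sum of products $b_{l_1}\cdots b_{l_h}$ with $\sum l_\nu\le i$, including the empty product.

The induction hypothesis bounds all moments of $b_l$, for $l<j$, by $Cr^{-l}(1+\ell/r)$. It also gives $\|b_j\|_{L^p(\mathbb P)}\le\ell M_n+Cr^{-j}$. The factor $b_j$ occurs only alone, and only when $k_r$ is not differentiated. Hölder's inequality therefore yields
$$\|\nabla_x^j(k_rU_{A_n})\|_{L^p(\mathbb P)}\le Cr^{-2}(1+\ell/r)^{-2}(r^{-j}+rM_n).$$

Given $A_n$, the vector $\nabla^j(S_{A_n,r}W_n)(x)$ is centred Gaussian. Its variance is the squared $L^2(dy)$ norm of this differentiated kernel. By Minkowski's inequality,
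$$\|\nabla^j(A_{n+1}-A_n)(x)\|_{L^p(\mathbb P)}\le CR_n(r_n^{-j-1}+M_n).$$
So $m_n=r_{n-1}^{j+1}M_n$ satisfies $m_0=0$ and $m_{n+1}\le C(r_n/r_{n-1})m_n+C$. Since $r_n/r_{n-1}\to0$ uniformly in $r_0\le1/2$, the sequence $m_n$ is uniformly bounded. Both claims follow. ∎

The Gagliardo–Nirenberg inequality with large $p$ now gives, for each $c>0$,
$$\mathbb E\|A_{n+1}-A_n\|_{C^j}\le CR_nr_n^{-j-1-c/2}.\tag{4}$$

### 2.4. The coupling

Let $G$ be a group from Theorem 2(c). In class $H^s$ put $k=\lceil s\rceil$, in class $C^k$ put $s=k$, and in class $C^\infty$ put $s=k=2$. Thus $s>1$ in every case.

Each $g\in G$ has approximations $g^{[r]}\in\mathcal G^\infty$, for small $r>0$, with
$$\|g^{[r]}\|_{C^j}\le C_jr^{-j},\qquad \|g^{[r]}-g\|_{H^t}=o(r^{s-t})\quad(0\le t\le s).\tag{5}$$
In class $C^k$ we also have $\|g^{[r]}-g\|_{C^j}=o(r^{k-j})$ for $j\le k$.

For smooth $g$ we take $g^{[r]}=g$. Otherwise, mollify at scale $r$ in local trivialisations, using a kernel with enough vanishing moments, and project fibrewise onto the group bundle. The projection is Lipschitz and acts continuously on $H^s$ and $C^k$. This gives the endpoint estimates, and the others follow by interpolation.

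Let $O_\lambda\subset\mathcal A$ be the open set defined by $\|A\|_{C^j}<\lambda^{j+1}$ for $0\le j<k$.

**Proposition 6.** *Let $D\subset G$ be finite and $\varepsilon>0$. For arbitrarily large $\lambda$ there is a Borel probability measure $\nu$ on $\mathcal A$ such that*
$$\nu(O_\lambda)\ge1-\varepsilon,\qquad \|g^{[1/\lambda]}\nu-\nu\|_{TV}\le\varepsilon\quad(g\in D).$$

*Proof.* **Parameters.** Choose $0<c<\min(1,s-1)$ and an integer $i_0$ with $c(4/3)^{i_0}\ge k+1$. Choose $\alpha\in(1,3/2]$ so close to $1$ that
$$s/\alpha-1>\alpha c,\qquad \alpha^{i_0+1}(k-c/2)<k.\tag{6}$$
Choose $R_0$ with $\|\nabla g^{[r]}\|_{L^2}\le\varepsilon R_0/2$ for all $g\in D$ and all small $r$. Then choose $\eta$ with $C_*\gamma R_0\le1/8$.

It remains to choose $r_0$, an integer $n_0\ge1$, and $R_1,R_2,\dots$ The constants in (8) below do not depend on these choices. Put $\lambda=1/r_{n_0-1}$.

**Coupling two chains.** Fix $g\in D$. Put $g_n=g^{[r_{n-1}]}$ for $n\le n_0$, and $g_n=g^{[1/\lambda]}$ for $n\ge n_0$. We couple two copies $A_n,\tilde A_n$ of (3), with noises $W_n,\tilde W_n$. Write
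$$A_n'=g_n\cdot\tilde A_n,\qquad e_n=A_n'-A_n .$$
Note that $\operatorname{Ad}_{g_n}\tilde W_n$ is a white noise. Given the past, we can couple the two noises so that
$$\operatorname{Ad}_{g_n}\tilde W_n=W_n-e_n/R_n\tag{7}$$
except with probability at most $\|e_n\|_{L^2}/R_n$. For this, use a maximal coupling of the one-dimensional Gaussian components along $e_n$, and equal components orthogonal to $e_n$. Each chain then has the law prescribed by (3).

Let $\Omega_n$ be the event that (7) holds at steps $0,\dots,n-1$, and put $\delta_n^2=\mathbb E[1_{\Omega_n}\|e_n\|_{L^2}^2]$. Write $S=S_{A_n,r_n}$ and $S'=S_{A_n',r_n}$. On $\Omega_{n+1}$, gauge covariance gives
$$e_{n+1}=(1-S')e_n+R_n(S'-S)W_n+\bigl(g_{n+1}\cdot\tilde A_{n+1}-g_n\cdot\tilde A_{n+1}\bigr).$$
Let $t_n$ and $t_n'$ be the $L^2(\mathbb P\times X)$ norms of the first and third terms. Since $W_n$ is independent of the past, (1) gives
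$$\delta_{n+1}\le t_n+\frac{R_n}{8R_0}\delta_n+t_n'.$$

By (5), $A_n'$ also satisfies the first estimate of Lemma 5. Hence $\|\nabla_{A_n'}^je_n\|_{L^2(\mathbb P\times X)}\le C_jr_{n-1}^{-j-1}$. Using (2), (5) and Lemma 5, we get for every $m$
$$\begin{aligned}
t_n&\le C_mr_n^{\,m-(m+1)/\alpha},\\
t_n'&\le C\bigl(r_n^{-1}\|g_{n+1}-g_n\|_{L^2}+\|g_{n+1}-g_n\|_{H^1}\bigr)\le Cr_n^{\,s/\alpha-1}.
\end{aligned}\tag{8}$$
Moreover $t_n'=0$ for $n\ge n_0$.

**The amplitudes.** The first exponent in (8) tends to infinity with $m$. Also, $\sup_n2^nr_n^a\to0$ as $r_0\to0$, for each $a>0$. By (6) and (8), we can therefore fix a small $r_0$ and numbers $1\le N_n\to\infty$, independently of $n_0$ and $R_1,R_2,\dots$, such that
$$t_n+t_n'\le\varepsilon2^{-n-3}R_0\,r_{n+1}^{N_n'},\qquad
N_n'=\begin{cases}c,&n<n_0,\\ N_n,&n\ge n_0.\end{cases}$$
Define $R_n=R_0\rho_n$, where
$$\rho_0=1,\qquad \rho_{n+1}=\max\bigl(\rho_n^2/2,\ r_{n+1}^{N_n'}\bigr).$$
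We have $\delta_0\le\varepsilon R_0/2$, and the recursion for $\delta_n$ gives by induction
$$\delta_n\le\varepsilon2^{-n-1}R_n.\tag{9}$$

Write $\rho_n=r_n^{a_n}$. Then $a_1>0$ is independent of $n_0$, and
$$a_{n+1}\ge\min\bigl(\tfrac43a_n,\ N_n'\bigr).\tag{10}$$
Thus $a_n\to\infty$. By (4), $A_n$ converges almost surely in $C^\infty$. Let $\nu$ be the law of its limit $A_\infty$.

By (9), the probability that (7) ever fails is at most $\sum\delta_n/R_n\le\varepsilon$. If it never fails, then $g^{[1/\lambda]}\cdot\tilde A_\infty=A_\infty$ almost surely, because $\delta_n\to0$. This proves the total variation bound.

**The size of $A_\infty$.** By (10), there is $n_1$, independent of $n_0$, with $a_n\ge c$ for $n\ge n_1$. If $n_0$ is large, (10) also gives $a_n\ge k+1$ for $n\ge n_0+i_0$. For $j<k$, summing (4) and using (6) yields
$$\mathbb E\|A_\infty\|_{C^j}\le Cr_{n_0+i_0}^{-(j+1-c/2)}
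=C\lambda^{\alpha^{i_0+1}(j+1-c/2)}=o(\lambda^{j+1})$$
as $n_0\to\infty$. So $\nu(O_\lambda)\ge1-\varepsilon$ for all large $n_0$. ∎

### 2.5. Proof of Theorem 2

Fix $x_0\in X$. The Polish group $\mathcal G^\infty$ acts freely on $\mathcal Z=\mathcal A\times P_{x_0}$. If $A=u\cdot A'$, then
$$\nabla u=uA'-Au.\tag{11}$$
Thus bounds on all derivatives of $A$ and $A'$ give bounds on all derivatives of $u$. By Arzelà–Ascoli, the orbits are closed.

An equivalence relation on a Polish space has a Borel selector if its classes are closed and saturations of open sets are Borel [5, Theorem 12.16]. Let $z\mapsto t(z)$ be such a selector for the orbits. We may assume that $t(z)\in O_\lambda\times P_{x_0}$ whenever the orbit of $z$ meets this open set: move $t(z)$ by the first suitable member of a dense sequence in $\mathcal G^\infty$.

Define $\pi:\mathcal Z\to\mathcal G^\infty$ by $z=\pi(z)\cdot t(z)$. This map is equivariant, and it is Borel because its graph is Borel. Let $\mu_\lambda$ be the image under $\pi$ of $\nu\otimes\mathrm{Haar}$. Proposition 6 and (11) give
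$$\|g^{[1/\lambda]}\mu_\lambda-\mu_\lambda\|_{TV}\le\varepsilon\quad(g\in D),\tag{12}$$
$$\mu_\lambda\{u:\|u\|_{C^j}\le C\lambda^j\text{ for }j\le k\}\ge1-\varepsilon,\tag{13}$$
with $C$ independent of $\lambda$.

(a) For smooth $g$, (12) is the required inequality. A weak\* cluster point of these measures, as $D$ grows and $\varepsilon\to0$, is an invariant mean on the bounded Borel functions.

(b) Push this mean forward to the larger gauge group. There $\mathcal G^\infty$ is dense, and left translation is norm-continuous on right uniformly continuous functions. So the mean is invariant on those functions.

(c) The smooth case follows from (a). Otherwise, let $g\in D$ and $h=(g^{[1/\lambda]})^{-1}g$. For $u$ in the set (13), conjugation by $u$ is uniformly bounded for the norms $\|f\|_{L^2}$ and $\|f\|_{H^k}+\lambda^k\|f\|_{L^2}$. By interpolation and (5),
$$\|u^{-1}hu-1\|_{H^s}\le C\bigl(\|h-1\|_{H^s}+\lambda^s\|h-1\|_{L^2}\bigr)\longrightarrow0,$$
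uniformly in such $u$. In class $C^k$, the Leibniz rule gives the same conclusion in the $C^k$ norm.

Since $gu=g^{[1/\lambda]}u\,(u^{-1}hu)$, (12) and (13) imply
$$\limsup_{\lambda\to\infty}\Bigl|\int\bigl(F(gu)-F(u)\bigr)\,d\mu_\lambda(u)\Bigr|\le4\varepsilon\|F\|_\infty$$
for every bounded left uniformly continuous $F$ on $G$. Taking weak\* cluster points, first in $\lambda$ and then in $(D,\varepsilon)$, gives the required mean. ∎

## 3. Dimension at least three

### 3.1. Reduction to a cube

Embed $Q=[-\frac12,\frac12]^3$ as a coordinate slice in a ball over which $P$ is trivial. Restrict gauge transformations to $Q$, and pass to a quotient $\bar K$ of $K$ with simple Lie algebra. By the trace theorem, this gives a continuous homomorphism $G\to H^{s_0}(Q,\bar K)$ for some $s_0\in(3/2,2)$.

Uniformly continuous functions pull back under this homomorphism. The maps $x\mapsto\exp(tx_i\tau)$ lift to smooth gauge transformations supported in the ball. It therefore suffices to prove the inequality of Theorem 3, with $g_j$ of this form, when
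$$G=H^s(Q,K),\qquad \tfrac32<s<2,\qquad \mathfrak k=\operatorname{Lie}K\text{ is simple}.$$

### 3.2. The inductive statement

Fix an invariant inner product on $\mathfrak k$ and an orthonormal basis $(\tau_a)$. To treat both uniform structures together, put $\mathbb K=K\times K$ and $\mathfrak K=\mathfrak k\oplus\mathfrak k$. The group $H^s(Q,\mathbb K)$ acts on $G$ by $(g,h)u=guh^{-1}$. We identify $\mathfrak k$ with the first summand of $\mathfrak K$, and let $\mathbb K$ act on $\mathfrak k^3$ by the adjoint action of its first factor.

The functions we differentiate are smooth functions of finitely many point values of $u\in G$, with values in finite-dimensional normed spaces. For $\xi\in H^s(Q,\mathfrak K)$, with norm $\|\xi\|$, define
$$D_\xi F(u)=\frac d{dt}\Big|_{t=0}F(e^{t\xi}u),\qquad
[F]=|F|+\sup_{\|\xi\|\le1}|D_\xi F|+\sup_{\|\xi\|,\|\zeta\|\le1}|D_\zeta D_\xi F|.$$
Thus $[F]$ is a function of $u$. The words *equivariant* and *invariant* refer to the constant maps $\mathbb K$. Put $D_{ia}=D_{x_i\tau_a}$. For $V=(V_1,V_2,V_3):G\to\mathfrak k^3$ put
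$$\operatorname{div}V=\sum_{i,a}\langle D_{ia}V_i,\tau_a\rangle .$$

Given a constant $B\geq1$ and a large integer $L$, put $\varepsilon=1/(L\log L)$. A pair $(V,\omega)$ is *admissible* if $V:G\to\mathfrak k^3$ is equivariant, $\omega:G\to[\varepsilon,B]$ is invariant, and
$$[V]\le B\omega,\qquad[\omega]\le B\omega\quad\text{on }G.$$
A point $u$ is *good* for the pair if $\operatorname{div}V(u)\ge\omega(u)^2$.

Divide $Q$ into $L^3$ equal cubes $q$ with centres $c_q$. Put $u_q(y)=u(c_q+y/L)$ for $y\in Q$.

**Proposition 7.** *For every sufficiently large $B$ there is $L\geq3$ with the following property. For each admissible pair $(V,\omega)$ there is an admissible pair $(V',\omega')$ such that $u$ is good for $(V',\omega')$ whenever all the $u_q$ are good for $(V,\omega)$.*

*Proof of Theorem 3 from Proposition 7.* Let $\phi:K\to\mathfrak k$ be smooth, conjugation-equivariant and equal to $\log$ near $1$. With $e_i$ the standard basis of $\mathbb R^3$, start from
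$$V_i^{(0)}(u)=\phi\bigl(u(e_i/2)u(0)^{-1}\bigr),\qquad\omega^{(0)}=1.$$
This pair is admissible for large $B$. Its divergence depends continuously on the three elements $u(e_i/2)u(0)^{-1}$, and equals $\frac32\dim\mathfrak k$ when they are all $1$. So every $u$ of sufficiently small oscillation is good.

Iterating the proposition gives $V^{(n)}$ with $[V^{(n)}]\le B^2$. Each $u\in G$ is uniformly continuous on $Q$, so $\operatorname{div}V^{(n)}(u)\ge\varepsilon^2$ for all large $n$, depending on $u$.

Let $F_{ia}$ be the pointwise limit of $\langle V_i^{(n)},\tau_a\rangle$ along a free ultrafilter. It is bounded, and $|F_{ia}(e^\xi u)-F_{ia}(u)|\le B^2\|\xi\|$ for all $\xi\in H^s(Q,\mathfrak K)$. Hence it is both left and right uniformly continuous. Taylor's formula, applied before taking the limit, gives
$$\sum_{i,a}\bigl(F_{ia}(e^{tx_i\tau_a}u)-F_{ia}(u)\bigr)\ge t\varepsilon^2-CB^2t^2\qquad(u\in G,\ t>0).$$
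Fix a small $t>0$ and rescale the functions. ∎

The rest of the paper proves Proposition 7. Constants $C$ depend only on $K$ and $s$, while constants $C_B$ may also depend on $B$. We take $L$ large in terms of $B$. All estimates, including the $o(\cdot)$ terms as $L\to\infty$, are uniform in $u$ and in the admissible pair.

### 3.3. Estimates on subcubes

Write $\operatorname{avg}$ for the average over the cubes $q$. A *step function* is constant on each $q$ and zero outside $Q$. Let $\bar f_q$ be the mean of $f$ on $q$, and $\bar f$ the corresponding step function. Let $\|\cdot\|_t$ be the norm of $H^t(\mathbb R^3)$, and let $[\cdot]_t$ be $[\cdot]$ computed with this norm.

We extend elements of $H^s(Q)$ to $\mathbb R^3$ by a fixed bounded extension operator. They act as bounded multipliers on $H^t$ for $|t|\le s$. Also $L^1\subset H^{-s}$.

For $\|\xi\|\le1$, write
$$\xi(c_q+y/L)=\bar\xi_q+\xi_q^\circ(y),\qquad
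\xi_q^\circ(y)=L^{-1}y\cdot\overline{\nabla\xi}_q+\xi_q^\sharp(y).$$
Then
$$\operatorname{avg}\|\xi_q^\sharp\|^2\le CL^{-2s},\qquad
\operatorname{avg}\|\xi_q^\circ\|^2\le CL^{-2},\qquad
\max_q\|\xi_q^\circ\|\le CL^{3/2-s}.\tag{14}$$
Indeed, $\xi_q^\sharp$ and its gradient have mean zero. By Poincaré's inequality and scaling, $\|\xi_q^\sharp\|^2$ is at most $CL^{3-2s}$ times the squared Gagliardo $H^{s-1}(q)$ seminorm of $\nabla\xi$. These squared seminorms have bounded sum over $q$. For the linear part, use $\operatorname{avg}|\overline{\nabla\xi}_q|^2\le C$ and $|\overline{\nabla\xi}_q|\le CL^{5/2-s}$. The latter follows from $H^{s-1}\subset L^{6/(5-2s)}$.

In particular, $\|\xi-\bar\xi\|_{L^\infty(Q)}+\|\nabla\xi-\overline{\nabla\xi}\|_{L^2(Q)}\le CL^{3/2-s}$. For a step function $f$, a fixed pointwise trilinear map $T$, and $\|\xi\|,\|\zeta\|\le1$, this implies
$$\|(\xi-\bar\xi)f\|_{-s}\le CL^{1/2-s}\|f\|_0,\tag{15}$$
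$$\|T(f,\bar\zeta,\overline{\nabla\xi})\|_{-s}\le C\|f\|_{1-s}+CL^{3/2-s}\|f\|_0.\tag{16}$$
For (15), note that $(\xi-\bar\xi)f$ has mean zero on every cube. A test function $\varphi$ may thus be replaced by $\varphi-\bar\varphi$, whose $L^2(Q)$ norm is at most $CL^{-1}\|\varphi\|_s$. For (16), removing the bars costs $CL^{3/2-s}\|f\|_0$ in $L^1$. The product of $\zeta$, $\nabla\xi$ and $\varphi$ then has $H^{s-1}$ norm at most $C\|\varphi\|_s$. Estimate (16) also holds without the factor $\bar\zeta$.

For an equivariant function $F$, put $\widehat F(u)=\sum_qF(u_q)1_q$. For constant $b\in\mathfrak K$, equivariance gives $D_bF=bF$ and $D_bD_\xi F=bD_\xi F-D_{[b,\xi]}F$. Hence
$$\begin{aligned}
D_\xi\widehat F&=\bar\xi\widehat F+\sum_q(D_{\xi_q^\circ}F)(u_q)1_q,\\
D_\zeta D_\xi\widehat F&=\bar\xi\bar\zeta\widehat F+\sum_q\bigl(\bar\xi_qD_{\zeta_q^\circ}F+\bar\zeta_qD_{\xi_q^\circ}F-D_{[\bar\zeta_q,\xi_q^\circ]}F+D_{\zeta_q^\circ}D_{\xi_q^\circ}F\bigr)(u_q)1_q .
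\end{aligned}\tag{17}$$
We call the two sums the *remainders*. For $\xi=x_i\tau_a$ we have simply $\xi_q^\circ=L^{-1}y_i\tau_a$.

Define the normalising factor
$$\sigma(u)=B\bigl(\operatorname{avg}\omega(u_q)^2\bigr)^{1/2}.$$
Since $\omega$ is invariant, (14) and (17) give
$$|D_\xi\sigma|+|D_\zeta D_\xi\sigma|\le C_BL^{3/2-s}\sigma,\qquad
|D_{ia}\sigma|\le C_BL^{-1}\sigma.\tag{18}$$
In particular $[\sigma^{-1}]\le2\sigma^{-1}$.

### 3.4. An almost covariant field

Put $\theta=L^{-2/5}$ and $\beta=L^{-4/5}$. For $b\in\mathfrak K^3$ write $x\cdot b=\sum x_ib_i$. To avoid losing a derivative in the induction, we approximate $b\mapsto D_{x\cdot b}V$ by finite differences:
$$\kappa(u)b=\dim(\mathfrak K^3)\int\frac{V(e^{\theta x\cdot b'}u)-V(u)}{\theta}\,\langle b',b\rangle\,db'.$$
Here $db'$ is the uniform probability measure on the unit sphere of $\mathfrak K^3$. The function $\kappa$ is equivariant. It takes values in $\operatorname{Hom}(\mathfrak K^3,\mathfrak k^3)$, which we give the Hilbert–Schmidt norm.

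Admissibility implies $\omega(e^\xi u)\le e^{B\|\xi\|}\omega(u)$. Also $D_\xi(V\circ g)=(D_{\operatorname{Ad}_g\xi}V)\circ g$, and the operators $\operatorname{Ad}_g$ for $g=e^{\theta x\cdot b'}$ are uniformly bounded on $H^s$. Together with Taylor's formula, these facts give
$$|\kappa b-D_{x\cdot b}V|\le C_B\theta\omega|b|,\qquad|\kappa|\le C_B\omega,\qquad[\kappa]\le C_B\theta^{-1}\omega.\tag{19}$$

Define step functions $v,w,z$, depending on $u$, and the new weight $\omega'$ by
$$v=\widehat V/\sigma,\qquad w=\widehat\kappa/\sigma,\qquad z=(v,\beta w),\qquad
\omega'=\bigl(\varepsilon^2+\|z\|_{-s}^2\bigr)^{1/2}.$$
By (14) and (17)–(19),
$$[v]_0\le C,\qquad\|w\|_0\le C_B,\qquad[w]_0\le C_B/\theta,\qquad[z]_0\le C.\tag{20}$$
The first constant is independent of $B$ because of the factor $B$ in $\sigma$. The last is independent of $B$ because $\beta/\theta\to0$.

**Lemma 8.** *We have $[z]_{-s}\le C\omega'$ and $\|D_{ia}z-x_i\tau_az\|_{s-2}=o(\omega')$.*

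*Proof.* Call a quantity *negligible* if it is at most $C_BL^{-c}\omega'$ for some $c=c(s)>0$. Since $L^{-1}\le\omega'\log L$, any quantity bounded by $C_BL^{-1-c}$ is negligible. Interpolation also gives the following rule.

$(*)$ If $\|f\|_0\le C_B/L$ and $\|f\|_{-s}$ is negligible, then $\|f\|_{1-s}$ and $\|f\|_{s-2}$ are negligible.

Since $\|w/L\|_{-s}\le L^{-1/5}\omega'$, the rule shows that $\|w/L\|_{1-s}$ is negligible.

We claim that the remainders in (17) for $F=V$ and $F=\beta\kappa$, divided by $\sigma$, are negligible in $H^{-s}$.

For $F=\beta\kappa$, their $L^1$ norms are at most $C_B\beta/(\theta L)=C_BL^{-7/5}$, by (14), (19) and Cauchy–Schwarz.

For $F=V$, the term with two derivatives has $L^1$ norm at most $CL^{1/2-s}$. In the other terms, substitute
$$D_{\xi_q^\circ}V=L^{-1}\kappa\,\overline{\nabla\xi}_q+O\Bigl(C_B\omega\bigl(\theta L^{-1}|\overline{\nabla\xi}_q|+\|\xi_q^\sharp\|\bigr)\Bigr),$$
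and likewise for $\zeta_q^\circ$ and $[\bar\zeta_q,\xi_q^\circ]$. After division by $\sigma$, the errors have $L^1$ norm at most $C_B(\theta/L+L^{-s})$. The main terms have the form (16) with $f=w/L$, so they are negligible. This proves the claim.

By (15), applied once or twice,
$$\|\bar\xi z\|_{-s}+\|\bar\xi\bar\zeta z\|_{-s}\le C\|z\|_{-s}+CL^{1/2-s}\le C\omega'.$$
With the claim and $[\sigma^{-1}]\le2\sigma^{-1}$, this proves the first assertion.

Finally, $D_{ia}z-x_i\tau_az$ is the sum of $(\bar x_i-x_i)\tau_az$, a remainder divided by $\sigma$, and $-(D_{ia}\sigma/\sigma)z$. Each term has $L^2$ norm at most $C_B/L$ and is negligible in $H^{-s}$. Apply $(*)$. ∎

By Lemma 8 and (20), the invariant function $\omega'$ satisfies
$$\varepsilon\le\omega'\le C,\qquad[\omega']\le C\omega'.\tag{21}$$

### 3.5. Three vector fields

Write $w=w^0+w^\perp$, where $w^0$ is the pointwise orthogonal projection onto the vectors fixed by the first factor of $\mathbb K$. There are no nonzero fixed vectors in $\mathfrak k^3$. Thus the part of $z$ orthogonal to the fixed vectors is $z^\perp=(v,\beta w^\perp)$, and
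$$\omega'^2=\|z^\perp\|_{-s}^2+\beta^2\|w^0\|_{-s}^2+\varepsilon^2.$$
We construct an equivariant field for each summand.

**The first summand.** This is the vector field proof of Hardy's inequality, carried out in frequency space. On $\mathbb R^3$ put
$$m(p)=\frac p{|p|^3}\int_0^{|p|}\frac{t^2\,dt}{(1+t^2)^s}.$$
This field is smooth and odd, with bounded derivatives. Its divergence is $(1+|p|^2)^{-s}$. Since $s>3/2$, we have $|m(p)|\le C(1+|p|)^{-2}$.

Let $M_j$ be the Fourier multiplier with symbol $-\sqrt{-1}\,m_j(p)$. It is real and skew-adjoint, and
$$\sum_j[x_j,M_j]=(1-\Delta)^{-s},\qquad
|\langle M_jf,f'\rangle_0|\le C\|f\|_{-s}\|f'\|_{s-2}.\tag{22}$$
On the space of values of $z$, let $J$ be zero on the fixed vectors and the inverse of the Casimir operator $-\sum_a\tau_a^2$ on their orthogonal complement. Define
$$H_j=\sum_a\langle J\tau_aM_jz,z\rangle_0\,\tau_a .$$
The field $H$ is equivariant. By (20), (22) and Lemma 8,
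$$[H]\le C[z]_{-s}[z]_0\le C\omega'.$$

The operator $J\tau_aM_j$ is symmetric. Lemma 8 and (22) therefore give
$$\operatorname{div}H=2\sum_{j,a}\langle J\tau_aM_j(x_j\tau_az),z\rangle_0+o(\omega'^2).$$
The main term equals
$$-2\sum_j\langle M_jx_jz^\perp,z^\perp\rangle_0=\sum_j\langle[x_j,M_j]z^\perp,z^\perp\rangle_0.$$
Hence
$$\operatorname{div}H=\|z^\perp\|_{-s}^2+o(\omega'^2).\tag{23}$$

**The second summand.** Put $b_{ia}=e_i\otimes\tau_a\in\mathfrak K^3$. The adjoint representation of $\mathfrak k$ is absolutely irreducible. By Schur's lemma, $w^0$ vanishes on the second summand $(0\oplus\mathfrak k)^3$, and $w^0b_{ia}$ takes values in $\mathbb R^3\otimes\tau_a$. In particular, $w^0$ is fixed by all of $\mathbb K$. Define the equivariant field
$$Z_i=L\beta^2\sum_a\langle w^0b_{ia},v\rangle_{-s}\,\tau_a .$$
Then
$$[Z]\le CL\beta^2[w]_0[v]_{-s}\le C_BL^{-1/5}\omega'\le\omega'.$$

The projection onto fixed vectors kills $\bar x_i\tau_aw$. So (17)–(19) give
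$$\|D_{ia}w^0\|_0\le\frac{C_B}{\theta L},\qquad
D_{ia}v=\bar x_i\tau_av+\frac1Lwb_{ia}-\frac{D_{ia}\sigma}\sigma v+O_{L^2}\Bigl(\frac{C_B\theta}L\Bigr).$$
The values of $\tau_av=[\tau_a,v]$ are orthogonal to $\mathbb R^3\otimes\tau_a$. Thus the first term of $D_{ia}v$ contributes nothing to $\operatorname{div}Z$. The second contributes
$$\beta^2\sum_{i,a}\langle w^0b_{ia},wb_{ia}\rangle_{-s}=\beta^2\|w^0\|_{-s}^2.$$
All the remaining contributions, including that of $D_{ia}w^0$, are bounded by
$$C_B\bigl(\beta^2\theta^{-1}\omega'+\beta\omega'^2+\beta\theta\omega'\bigr).$$
Since $\beta^2/\theta=\beta\theta=L^{-6/5}=o(\varepsilon)$, we obtain
$$\operatorname{div}Z=\beta^2\|w^0\|_{-s}^2+o(\omega'^2).\tag{24}$$

**The third summand.** Put
$$h=L\sigma,\qquad\ell=\log(1+1/h),\qquad\delta=(\log\log L)^{-1/2},$$
and define the equivariant field
$$Y=\delta h\ell\int_Qv=\delta\ell L\operatorname{avg}V(u_q).$$
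The function $f(h)=h\log(1+1/h)$ is increasing on $(0,\infty)$, and $f$, $hf'$ and $h^2f''$ are bounded. By (18) and Lemma 8, $[Y]\le C[v]_{-s}\le C\omega'$.

Since $\langle[\tau_a,V_i],\tau_a\rangle=0$, (17) gives
$$\operatorname{div}\bigl(L\operatorname{avg}V(u_q)\bigr)=\operatorname{avg}(\operatorname{div}V)(u_q).$$
Now assume that all the $u_q$ are good. The right side is then at least $\sigma^2/B^2$. Put $\Gamma=\delta\ell\sigma^2/B^2$. Using (18) and $\ell\ge(1+h)^{-1}\ge(1+h)^{-2}$, we get
$$\operatorname{div}Y\ \ge\ \Gamma-\frac{C_B\delta\sigma}{1+h}\,\omega'
\ \ge\ \Gamma-C_B\sqrt{\delta\Gamma}\,\omega'
\ \ge\ \frac\Gamma2-C_B\delta\,\omega'^2 .$$
We have $h\ge L\varepsilon=1/\log L$, and $h^2\log(1+1/h)$ is increasing. Therefore, for large $L$,
$$\Gamma\ge\delta B^{-2}\varepsilon^2\log\log L\ge2\varepsilon^2 .$$
It follows that
$$\operatorname{div}Y\ge\varepsilon^2-o(\omega'^2).\tag{25}$$

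**Conclusion.** Set $V'=2(H+Z+Y)$. This field is equivariant and satisfies $[V']\le C\omega'$ on all of $G$. This constant and those in (21) are independent of $B$. Choose $B$ larger than all of them, and then $L$ large. The pair $(V',\omega')$ is then admissible.

If all the $u_q$ are good, (23)–(25) give
$$\operatorname{div}V'(u)\ge(2-o(1))\,\omega'(u)^2\ge\omega'(u)^2.$$
This proves Proposition 7, and with it Theorems 3 and 1. ∎

## References

1. E. Abbe, L. Massoulié, A. Montanari, A. Sly, N. Srivastava, *Group synchronization on grids*, arXiv:1706.08561.
2. B. Bringmann, S. Cao, M. Hairer, W. Zhao, *Construction of the 2D non-Abelian Yang–Mills–Higgs measure via stochastic quantisation*, arXiv:2611.03640.
3. A. Carey, H. Grundling, *On the problem of the amenability of the gauge group*, Lett. Math. Phys. 68 (2004), 113–120; arXiv:math-ph/0401031.
4. M. Hairer, *Exponential mixing properties of stochastic PDEs through asymptotic coupling*, Probab. Theory Related Fields 124 (2002), 345–380.
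5. A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
6. M.-P. Malliavin, P. Malliavin, *Integration on loop group III. Asymptotic Peter–Weyl orthogonality*, J. Funct. Anal. 108 (1992), 13–46.
7. V. Pestov, *An amenability-like property of finite energy path and loop groups*, C. R. Math. 358 (2020); arXiv:2008.00344.
8. V. Pestov, *Amenability of finite energy path and loop groups*, Groups Geom. Dyn. 20 (2026), 749–769; arXiv:2307.00403.
9. V. Pestov, F. M. Schneider, *On invariant means and pre-syndetic subgroups*, arXiv:2301.07828.
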